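\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{ex}{Example}
\newtheorem{rem}{Remark}

\theoremstyle{plain}
\newtheorem{defin}{Definition}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title[A reflection principle for H\"older continuous maps]{A reflection
principle for H\"older continuous CR--maps between spheres of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that for every $\alpha\in(0,1)$ and all sufficiently large $n$, an
$\alpha$--H\"older CR--map from a piece of the unit sphere in $\C^n$ to the unit
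sphere in $\C^N$ is rational if $N\leq n^{1+\alpha/1000}$. For small $\alpha$ this
fails when $N\geq n^{1+30\alpha}$.
\end{abstract}
\maketitle

\section{The defect of a map between balls}

Let $\B^n$ be the unit ball of $\C^n$, let $M\subset\partial\B^n$ be open and
connected, and let $H\colon M\to\partial\B^N$ be a continuous CR--map. By Lamel's
reflection principle \cite{La}, $H$ extends holomorphically near every point at
which it is of class $C^{k_0}$ and $k_0$--nondegenerate. The proof differentiates
the identity $|H|^2=1$ along the CR--vector fields, so it needs these derivatives
from the start. We will show that in large dimensions any H\"older exponent is
enough, and we will determine in which codimensions this is so. In place of
derivatives on $M$ we use an invariant defined inside the ball. On each ball, let
\[
\kappa_z(v)=\frac{|v|^2}{1-|z|^2}+\frac{|\ip vz|^2}{(1-|z|^2)^2}
\]
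be the complex hyperbolic metric.

\begin{defin}\label{D:defect}
Let $F\colon\B^n\to\B^N$ be holomorphic. The \emph{defect} of $F$ is the Hermitian
form $\kappa-F^*\kappa$, that is, the complex Hessian of $\log Q_F$, where
\[
Q_F(z)=\frac{1-|F(z)|^2}{1-|z|^2}.
\]
Its eigenvalues at $a\in\B^n$ with respect to $\kappa_a$ are denoted by
$\beta_1(a)\geq\dots\geq\beta_n(a)$.
\end{defin}

The invariance of these eigenvalues is checked in Lemma~\ref{L:inv}. Our main
results are the following two theorems, in which $C_0$ is a sufficiently large
absolute constant.

\begin{thm}\label{T:main}
Let $0<\alpha<1$, $n\geq\exp(C_0\alpha^{-2})$ and $N\leq n^{1+\alpha/1000}$. Then
every CR--map $H\colon M\to\partial\B^N$ which is H\"older continuous with exponent
$\alpha$ is the restriction of a rational map, holomorphic in a neighbourhood of
$\overline{\B^n}$.
\end{thm}

\begin{thm}\label{T:sharp}
Let $0<\alpha\leq1/28$, $n\geq\exp(C_0\alpha^{-2})$ and $N\geq n^{1+30\alpha}$. Then
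there is a proper holomorphic map $\B^n\to\B^N$ which is H\"older continuous with
exponent $\alpha$ on $\overline{\B^n}$ and is not rational.
\end{thm}

Theorem~\ref{T:main} makes the classification of rational sphere maps available for
H\"older maps. For instance, if in addition $N\leq2n-2$ and $H$ is not constant,
then by Faran's theorem \cite{Fa} $H$ is equivalent to $z\mapsto(z,0)$ under
automorphisms of the two balls.

Together, the two theorems give the order of magnitude of the critical regularity.
For $N\geq n$, let $\alpha^*(n,N)$ be the supremum of the $\alpha\in(0,1)$ for which
there is a nonrational proper holomorphic map $\B^n\to\B^N$ of class
$C^\alpha(\overline{\B^n})$, and let it be $0$ if there is no such $\alpha$.

\begin{cor}
Write $N=n^{1+s}$ and $\alpha_n=(C_0/\log n)^{1/2}$. Then
$\alpha^*(n,N)\leq\max\{1000s,\alpha_n\}$, and
\[
s/30\leq\alpha^*(n,N)\leq1000s\qquad\text{if }\ 30\alpha_n\leq s\leq1 .
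\]
In particular, as $n\to\infty$, we have $\alpha^*(n,N)\to0$ if and only if
$\log N/\log n\to1$.
\end{cor}

Theorem~\ref{T:main} will follow from a statement about the defect in which no
boundary values appear.

\begin{thm}\label{T:rank}
There is an absolute constant $C_1$ with the following property. Let $0<\alpha<1$,
$n\geq\exp(C_1\alpha^{-2})$ and $N\leq n^{1+\alpha/900}$. If $F\colon\B^n\to\B^N$ is
holomorphic and
\begin{equation}\label{E:growth}
\sup_{z\in\B^n}\frac{1-|F(z)|^2}{(1-|z|^2)^\alpha}<\infty ,
\end{equation}
then the defect of $F$ has rank less than $n/4$ at every point.
\end{thm}

\begin{ex}
The Whitney map $F(z)=(z_1,\dots,z_{n-1},z_nz)$ into $\B^{2n-1}$ has
$Q_F=1+|z_n|^2$. Its defect has rank one, so the defect in Theorem~\ref{T:rank} need
not vanish.
\end{ex}

\begin{ex}
The symmetric square $F(z)=z\otimes z$ into $\B^{n(n+1)/2}$ has $Q_F=1+|z|^2$. It
satisfies \eqref{E:growth}, and its defect has rank $n$. Thus Theorem~\ref{T:rank}
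needs a bound on $N$ even for polynomial maps.
\end{ex}

\begin{ex}
For every $n\geq2$, Dor \cite{Do} and Hakim \cite{Ha} constructed nonrational proper
maps $\B^n\to\B^{n+1}$ which are continuous on the closed ball. Hence continuity
cannot replace the H\"older condition in Theorem~\ref{T:main}. By that theorem, a
nonrational map of this kind is nowhere H\"older continuous with exponent $\alpha_n$
on the sphere once $n$ is large.
\end{ex}

Let us compare these results with earlier work. Webster \cite{We} proved that $C^3$
proper maps $\B^n\to\B^{n+1}$ are equivalent to linear ones for $n\geq3$.
Forstneri\v{c} \cite{Fo2} proved rationality for maps of class $C^{N-n+1}$ in every
codimension. Huang \cite{Hu1} obtained linearity for $C^2$ maps with $N\leq2n-2$, and
Huang, Ji and Xu \cite{HJX} obtained rationality for $C^3$ maps with
$N\leq n(n+1)/2$. Whether $C^1$ suffices in Huang's theorem is recorded as a
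long--standing problem in \cite{HJY}. For H\"older maps, rigidity was recently proved
in \cite{HPS} when the exponent exceeds $1/2$ and the map has many symmetries. In the
other direction, continuous nonrational maps go back to L{\o}w \cite{Lo} and
Forstneri\v{c} \cite{Fo1}, and Stens{\o}nes \cite{St} obtained H\"older continuous
examples.

The new ingredient in our proof is Lemma~\ref{L:tail}. It says that if $N$ is not
much larger than $n$, then nonlinear Taylor terms of low degree keep the map
away from the target sphere over a long range of scales. Its proof rests on a
comparison of Gaussian norms, of the kind found in \cite{BD}. Adapting a random
increment to a Hessian is an idea familiar from Subag's work on spin glasses
\cite{Su}. The passage from linearity on lines to rationality follows the idea of
\cite{Hu2} and \cite{HJX}.

\begin{rem}
Our results concern spheres, and the proof uses their automorphisms. We do not treat
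general real--analytic hypersurfaces or small values of $n$, and we have not tried to
optimize the constants.
\end{rem}

We end this section with the basic properties of the defect. Let $\varphi_a$ be the
involutive automorphism of the ball which exchanges $0$ and $a$. It is a projective
transformation, it preserves $\kappa$, and
\begin{equation}\label{E:phi}
1-|\varphi_a(b)|^2=\frac{(1-|a|^2)(1-|b|^2)}{|1-\ip ba|^2}
\end{equation}
(see \cite[Chapter 2]{Ru}).

\begin{lem}\label{L:inv}
Let $F\colon\B^n\to\B^N$ be holomorphic, $a\in\B^n$, and
$F^a=\varphi_{F(a)}\circ F\circ\varphi_a$.
\begin{enumerate}
\item The eigenvalues of the defect of $F^a$ at $b$ are the numbers
$\beta_j(\varphi_a(b))$. In particular, the $\beta_j(a)$ are the eigenvalues of
$I-(F^a)'(0)^*(F^a)'(0)$, and they lie in $[0,1]$.
\item If $\beta_n(a)=0$, then there are $v\in\C^n\setminus\{0\}$ and $\lambda\in\C$
such that, for small $w\in\C$,
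\begin{equation}\label{E:line}
F(a+wv)=F(a)+\frac{w}{1-\lambda w}\,F'(a)v .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The first part follows from the invariance of $\kappa$ and the Schwarz lemma. If
$\beta_n(a)=0$, there is a unit vector $e$ with $|(F^a)'(0)e|=1$. By Parseval's
identity, $w\mapsto F^a(we)$ is linear. Hence $F$ agrees with a projective linear map
on the complex line which contains the points $\varphi_a(we)$, and this is
\eqref{E:line}.
\end{proof}

\section{Preliminaries}\label{S:prel}

From now on, $c$ and $C$ denote positive absolute constants which may change from
line to line. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the
Hilbert--Schmidt norm. In this section we work in $\C^m$, and we write $\sigma$ for
the invariant probability measure on $\Sp=\partial\B^m$.

Let $\xi$ be a standard complex Gaussian vector in $\C^m$, so that $\E\,\xi\xi^*=I$
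and $\E\,\xi\xi^T=0$. Put $(m)_k=m(m+1)\cdots(m+k-1)$. A function which is positively
homogeneous of degree $2k$ has expectation $(m)_k$ times its mean over $\Sp$. On
holomorphic polynomials, $\partial_i=\partial/\partial z_i$ is the adjoint of
multiplication by $z_i$ for the inner product $\E f(\xi)\overline{g(\xi)}$.
Consequently, if $f$ is homogeneous of degree $k$, then
\begin{equation}\label{E:fock}
\sum_i\E|\partial_if(\xi)|^2=k\,\E|f(\xi)|^2,\qquad
\sum_i\int|\partial_if|^2\,d\sigma=k(m+k-1)\int|f|^2\,d\sigma .
\end{equation}
In the same way,
$\E|\sum X_i(\xi)\bar\xi_i|^2=\sum\E|X_i(\xi)|^2+\E|\sum\partial_iX_i(\xi)|^2$ for
holomorphic polynomials $X_i$. If these are homogeneous of degree $k-1$, it follows
that
\begin{equation}\label{E:div}
\int\Bigl|\sum_iX_i(\zeta)\bar\zeta_i\Bigr|^2d\sigma\geq
\frac1{m+k-1}\sum_i\int|X_i|^2\,d\sigma .
\end{equation}

Now let $P$ be a complex symmetric matrix with $\|P\|\leq s$. By Takagi's
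factorization $P=U\operatorname{diag}(p_i)U^T$, with $U$ unitary and $p_i\geq0$, there
is a centred Gaussian vector $y$ with $\E\,yy^*=sI$ and $\E\,yy^T=P$. Its covariance
as a vector in $\mathbb R^{2m}$ has the eigenvalues $(s\pm p_i)/2\leq s$. The next
lemma shows that, after averaging over the phase of $P$, such a vector gives every
holomorphic polynomial at least its usual Gaussian norm.

\begin{lem}\label{L:gauss}
Let $\omega$ be uniformly distributed on the unit circle. Given $\omega$, let $y$ be
centred Gaussian with $\E\,yy^*=sI$ and $\E\,yy^T=\omega P$. Then every holomorphic
polynomial $f$ satisfies
\[
\E|f(y)|^2\geq\E|f(\sqrt s\,\xi)|^2+
\frac14\Bigl|\sum_{i,j}P_{ij}\,\partial_i\partial_jf(0)\Bigr|^2 .
\]
\end{lem}

\begin{proof}
Let $\Lambda=\frac12\sum P_{ij}\partial_i\partial_j$. By Wick's formula, the
conditional expectation of $|f(y)|^2$ given $\omega$ is
\[
\exp\Bigl(s\sum\partial_i\bar\partial_i+\omega\Lambda+\bar\omega\bar\Lambda\Bigr)
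(f\bar f)\Big|_{0}=\E\bigl|(e^{\omega\Lambda}f)(\sqrt s\,\xi)\bigr|^2 .
\]
Averaging over $\omega$ gives
$\sum_{j\geq0}(j!)^{-2}\,\E|(\Lambda^jf)(\sqrt s\,\xi)|^2$. We keep the terms $j=0,1$
and use $\E(\Lambda f)(\sqrt s\,\xi)=(\Lambda f)(0)$.
\end{proof}

Let $G\colon\B^m\to\B^N$ be holomorphic with $G(0)=0$, and let $G=\sum_{k\geq1}G_k$
be its homogeneous expansion. We regard $G_1$ as a matrix and put
\[
B=I-G_1^*G_1,\qquad \tau=\frac1m\tr B,\qquad \mu_k=\int|G_k|^2\,d\sigma,\qquad
T_j=\tau-\sum_{k=2}^j\mu_k .
\]
Parseval's identity on the discs through the origin gives
\begin{equation}\label{E:parseval}
\sum_{k\geq2}|G_k(\zeta)|^2\leq\ip{B\zeta}{\zeta},\qquad\zeta\in\Sp .
\end{equation}
Hence $\tau=T_1\geq T_2\geq\dots\geq0$.

\begin{lem}\label{L:tail}
Assume that $m\geq C$ and $\|B\|\leq\beta$, where $\beta>0$. Then for all integers
$2\leq k\leq L\leq m^{1/5}$,
\[
T_L\geq c\,\frac{m^2\mu_k^2}{N^2k^2\beta}-C\beta m^{-3/10}.
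\]
\end{lem}

\begin{proof}
We may assume that $\mu_k>0$. Choose a component $f$ of $G_k$ with
$\int|f|^2d\sigma\geq\mu_k/N$, and let $A=(\partial_i\partial_jf)$ be its Hessian
matrix. Put $s=1/(km)$ and $x=((1-1/k)/m)^{1/2}\xi$. Given $x$, let $y$ be as in
Lemma~\ref{L:gauss} with
\[
P=s\,\overline{A(x)}/\|A(x)\|,
\]
taking $P=0$ if $A(x)=0$. The vector $z=x+y$ satisfies $\E\,zz^*=I/m$. If $y$ is
replaced by an independent copy of $\sqrt s\,\xi$, then $z$ has the law of
$\xi/\sqrt m$, and
\[
\E|G_j(\xi/\sqrt m)|^2=m^{-j}(m)_j\,\mu_j\geq\mu_j .
\]
We apply Lemma~\ref{L:gauss}, conditionally on $x$, to all components of the maps
$G_j(x+\cdot)$, and keep the last term only for $f$. With the Cauchy--Schwarz
inequality this gives
\begin{equation}\label{E:lower}
\E\sum_{j=2}^L|G_j(z)|^2-\sum_{j=2}^L\mu_j\geq
\frac{s^2}4\,\E\frac{\|A(x)\|_2^4}{\|A(x)\|^2}\geq
\frac{s^2}4\,\frac{(\E\|A(x)\|_2^2)^2}{\E\|A(x)\|^2}.
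\end{equation}

Using \eqref{E:fock} twice, we find
\[
\E\|A(x)\|_2^2=\Bigl(\frac{1-1/k}{m}\Bigr)^{k-2}k(k-1)\,(m)_k\int|f|^2d\sigma
\geq c\,k^2m^2\mu_k/N .
\]
By \eqref{E:parseval} we have $|f|\leq\sqrt\beta$ on $\Sp$. Since $A(x)$ is
symmetric, $\|A(x)\|=\max_{|v|=1}|v^TA(x)v|$. Cauchy's estimate on discs of radius
$|x|/k$ therefore gives $\|A(x)\|\leq2e\sqrt\beta\,k^2|x|^{k-2}$. Moreover,
\begin{equation}\label{E:xmom}
\E|x|^{2p}\leq m^{-p}(m)_p\leq C\qquad\text{for integers }0\leq p\leq L .
\end{equation}
Hence the right hand side of \eqref{E:lower} is at least
$cm^2\mu_k^2/(N^2k^2\beta)$.

To bound the left hand side, put $X=|z|^2-1$. By \eqref{E:parseval} and homogeneity,
\[
\sum_{j=2}^L|G_j(z)|^2\leq\max(1,|z|)^{2L-2}\ip{Bz}z
\leq\ip{Bz}z+\beta\bigl((1+|X|)^L-1\bigr).
\]
The first term has expectation $\tau$. Next, $X$ is the sum of $|x|^2-(1-1/k)$ and
$|z|^2-|x|^2-1/k$. The former has mean zero and variance at most $1/m$. Given $x$ and
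$\omega$, the latter has mean zero and variance at most $C(1+|x|^2)/m$. For a
polynomial of degree two in Gaussian variables, the $L^p$ norm is at most $p$ times
the $L^2$ norm \cite[Theorem 5.10]{Ja}. Together with \eqref{E:xmom}, this shows that
$\E|X|^p\leq(Cp/\sqrt m)^p$ for $1\leq p\leq L$. Thus
\[
\E(1+|X|)^L-1\leq\sum_{p=1}^L\frac{L^p}{p!}\Bigl(\frac{Cp}{\sqrt m}\Bigr)^p
\leq\frac{CL}{\sqrt m}\leq Cm^{-3/10}.
\]
So the left hand side of \eqref{E:lower} is at most $T_L+C\beta m^{-3/10}$.
\end{proof}

The last lemma will control the part of $G-G_1$ which is tangent to the image of
$G_1$. What matters is that the exponent of $D$ is less than $2$.

\begin{lem}\label{L:tangent}
Let $g\colon\B^m\to\C^m$ be holomorphic, with $g(0)=0$, $\|g'(0)\|\leq\beta$ and
$\real\ip{g(z)}z\leq0$ on $\B^m$. If $2\leq D\leq m^{1/5}$ and $t=1-1/D$, then
\[
\frac1m\int\|g'(\sqrt t\,\zeta)-g'(0)\|_2^2\,d\sigma(\zeta)\leq C\beta^2D^{7/4}.
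\]
\end{lem}

\begin{proof}
We may assume that $\beta=1$. Write $g=\sum g_k$, and put
$p(z)=-\real\ip{g(z)}z$ and $c_k(\zeta)=-\ip{g_{k+1}(\zeta)}\zeta$. For $\zeta\in\Sp$
and $|w|<1$ we have
\[
p(w\zeta)=|w|^2u_w(\zeta),\qquad u_w(\zeta)=\real\sum_{k\geq0}c_k(\zeta)w^k .
\]
Thus $u_w(\zeta)$ is a nonnegative harmonic function of $w$. As $|c_0|\leq1$,
Carath\'eodory's inequality gives $|c_k|\leq2$. On each great circle, $c_k$ is a
trigonometric polynomial of degree at most $k+2$. By Bernstein's inequality it has
Lipschitz constant at most $2(k+2)$ on $\Sp$. Hence $u_r$ has Lipschitz constant at
most $C(1-r)^{-2}$ for $0\leq r<1$. The functions $c_k$ with $k\geq1$ have mean zero,
and $u_r$ has mean at most $1$. The Poincar\'e inequality on $\Sp$, whose constant is
$1/(2m-1)$, now gives
\begin{equation}\label{E:poincare}
\int|c_k|^2d\sigma\leq\frac{Ck^2}m\quad(k\geq1),\qquad
\int u_r^2\,d\sigma\leq1+\frac{C}{m(1-r)^4}.
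\end{equation}

Put $r=(1-1/(2D))^{1/2}$, $\varrho=1-D^{-1/4}$ and $s_0=1/(2\sqrt D)$. Fix
$\zeta\in\Sp$ and a unit vector $v\perp\zeta$, and let $P(w)=p(r\zeta+wv)$ for
$|w|\leq s_0$. The point $z=r\zeta+wv$ satisfies $\varrho\leq|z|\leq1-1/(8D)$, and
$z/|z|$ is within distance $CD^{-1/2}$ of $\zeta$. By Harnack's inequality along the
radius through $z$ and the Lipschitz bound for $u_\varrho$,
\[
0\leq P(w)\leq2\,\frac{1-\varrho}{1-|z|}\,u_\varrho(z/|z|)\leq
K:=CD^{3/4}\bigl(1+u_\varrho(\zeta)\bigr).
\]
The function $P$ has the form $\real(f_1(w)+\bar wf_2(w))$ with $f_1,f_2$
holomorphic. Its Fourier coefficients of order $0$ and $1$ on the circle $|w|=s$ are
therefore
\[
P(0)+\gamma_0s^2\qquad\text{and}\qquad\partial_wP(0)\,s+\gamma_1s^3 ,
\]
with $\gamma_0,\gamma_1$ independent of $s$. Taking $s=s_0$ and $s=s_0/2$, we see
that $|\gamma_0|s_0^2+|\gamma_1|s_0^3\leq CK$. Since $P\geq0$, the second coefficient
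is bounded in modulus by the first. Hence
\[
|\partial_wP(0)|\,s\leq P(0)+CK(s/s_0)^2,\qquad0<s\leq s_0 .
\]
We choose $s=s_0(P(0)/K)^{1/2}$, or let $s\to0$ if $P(0)=0$, and obtain
\[
|\partial_wP(0)|^2\leq CD^{7/4}\bigl(1+u_\varrho(\zeta)\bigr)u_r(\zeta).
\]

Now $-2\partial_wP(0)=\ip v{r\,g'(r\zeta)^*\zeta+g(r\zeta)}$. Let $\Pi_\zeta$ be the
orthogonal projection onto $\zeta^\perp$. Taking the supremum over $v$ and using
\eqref{E:poincare}, we get
\[
\int\bigl|\Pi_\zeta\bigl(r\,g'(r\zeta)^*\zeta+g(r\zeta)\bigr)\bigr|^2d\sigma
\leq CD^{7/4}.
\]
Under $\zeta\mapsto e^{i\theta}\zeta$, the projection $\Pi_\zeta$ is invariant,
$g_k(\zeta)$ has frequency $k\geq1$, and $g_k'(\zeta)^*\zeta$ has frequency $2-k$.
Keeping only the nonpositive frequencies, we find
\[
\sum_{k\geq2}r^{2k}\int|\Pi_\zeta\,g_k'(\zeta)^*\zeta|^2d\sigma\leq CD^{7/4}.
\]
The component of $g_k'(\zeta)^*\zeta$ along $\zeta$ has length $k|c_{k-1}(\zeta)|$. By
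\eqref{E:poincare}, removing $\Pi_\zeta$ increases the sum by at most $CD^5/m\leq C$.
Applying \eqref{E:div} to each column of $g_k'$, we conclude that
\[
\sum_{k\geq2}\frac{r^{2k}}{m+k-1}\int\|g_k'\|_2^2\,d\sigma\leq CD^{7/4}.
\]
Finally, $t/r^2\leq1-1/(2D)$ and $D\leq m$, so that
$t^{k-1}/m\leq Cr^{2k}/(m+k-1)$ for all $k$. This proves the lemma.
\end{proof}

\section{Proof of the Reflection Principle}

We first show that a defect which is spread over many directions at one point is
amplified, in many directions, at another point. We keep the notation of
Section~\ref{S:prel}.

\begin{prop}\label{P:step}
There is an absolute constant $C_2$ with the following property. Let
$0<\epsilon\leq1/20$, $m\geq\exp(C_2\epsilon^{-2})$ and $N\leq m^{1+\epsilon/40}$. Let
$G\colon\B^m\to\B^N$ be holomorphic with $G(0)=0$, and assume that $\|B\|\leq\beta$
and $\tau\geq\beta/5>0$. Then there is a point $b\in\B^m$ at which $Q=Q_G(b)$
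satisfies
\[
Q-1\geq32\beta\,(1-|b|^2)^{\epsilon-1},
\]
and at which the defect of $G$ has at least $m/2-2$ eigenvalues that are not smaller
than $(Q-1)/(2Q)$.
\end{prop}

\begin{proof}
For $0\leq t<1$, put
\[
V(t)=\int\bigl(Q_G(\sqrt t\,\zeta)-1\bigr)\,d\sigma=\sum_{j\geq1}T_jt^j,\qquad
U(t)=(1-t)V(t)=\tau t-\sum_{k\geq2}\mu_kt^k .
\]
Then $U\leq\beta$. Since the $T_j$ decrease, $U(1-1/j)\geq T_j/4$ for $j\geq2$.

We begin by choosing the radius. Let $\eta=\epsilon/40$, $J=\lceil m^\eta\rceil$ and
$L=\lfloor m^{1/5}\rfloor$. If $T_J\geq\beta/10$, then
\[
J^\epsilon\,U(1-1/J)\geq c\beta m^{\epsilon^2/40}.
\]
Otherwise, $\mu_k\geq\beta/(10J)$ for some $2\leq k\leq J$. Lemma~\ref{L:tail} then
gives $T_L\geq c\beta m^{-6\eta}$, and so
\[
L^\epsilon\,U(1-1/L)\geq c\beta m^{\epsilon/20}.
\]
Let $K\geq64$ be an absolute constant, to be fixed below. If $C_2$ is large enough in
terms of $K$, then in both cases the maximum of $(1-t)^{-\epsilon}U(t)$ on
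$[0,1-1/L]$ is at least $K\beta$. Let $t$ be a point where it is attained, and put
$D=1/(1-t)$. Since $U\leq\beta$, we have $D^\epsilon\geq K$, so $2\leq D\leq m^{1/5}$.
The derivative of the maximized function is nonnegative at $t$. Therefore
\begin{equation}\label{E:radius}
V(t)\geq K\beta D^{1-\epsilon},\qquad-U'(t)\leq\epsilon V(t).
\end{equation}

Next we choose the point. Write $R=G-G_1$ and $Z=G_1^*R'$, and consider the positive
semidefinite matrix function
\[
Y=|Z+Z^*|+R'^*R',
\]
where $|Z+Z^*|$ is the absolute value of the Hermitian matrix $Z+Z^*$. As
$\|G_1\|\leq1$,
\begin{equation}\label{E:Y}
|G'(z)v|^2\leq|v|^2+\ip{Y(z)v}v .
\end{equation}
By the Schwarz lemma, $g(z)=G_1^*G(z)-z$ satisfies $\real\ip{g(z)}z\leq0$. Moreover,
$g'(0)=-B$ and $g'-g'(0)=Z$. Since $\tr|Z+Z^*|\leq2\sqrt m\,\|Z\|_2$,
Lemma~\ref{L:tangent} shows that the mean of $\frac1m\tr|Z+Z^*|$ over the sphere
$|z|^2=t$ is at most $C\beta D^{7/8}$. By \eqref{E:fock}, the mean of
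$\frac1m\tr R'^*R'$ over this sphere is
\[
\sum_{k\geq2}k\Bigl(1+\frac{k-1}m\Bigr)\mu_kt^{k-1}
\leq\tau-U'(t)+\frac{C\beta D^2}m .
\]
In view of \eqref{E:radius}, the mean of $\frac1m\tr Y$ is at most
$(\epsilon+C/K)V(t)$. We fix $K$ so large that this is at most $V(t)/8$. The mean of
$Q_G-1$ is $V(t)$, so there is a point $b$ with $|b|^2=t$ at which
\[
\frac{Q-1}4\geq\frac1m\tr Y(b)+\frac{V(t)}8 .
\]
In particular, $Q-1\geq V(t)/2\geq32\beta D^{1-\epsilon}$.

It also follows that at least $m/2$ eigenvalues of $Y(b)$ are at most $(Q-1)/2$. In
the span of the corresponding eigenvectors, impose the two linear conditions
$\ip vb=0$ and $\ip{G'(b)v}{G(b)}=0$. This leaves a subspace of dimension at least
$m/2-2$. For $v\neq0$ in this subspace, \eqref{E:Y} gives
\[
\frac{(G^*\kappa)_b(v)}{\kappa_b(v)}=\frac{|G'(b)v|^2}{Q|v|^2}\leq\frac{Q+1}{2Q}
=1-\frac{Q-1}{2Q}.
\]
The min--max principle completes the proof.
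\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rank}]
Let $\ell=\lfloor n/4\rfloor$, and put
$\Psi(z)=(1-|F(z)|^2)(1-|z|^2)^{-\alpha}$. We have to show that $\beta_\ell$ vanishes
identically. Suppose that $\beta=\beta_\ell(a)>0$ at some point $a$.

Let $B_a=I-(F^a)'(0)^*(F^a)'(0)$, and let $e_1,\dots,e_n$ be an orthonormal basis of
eigenvectors for the eigenvalues $\beta_1(a),\dots,\beta_n(a)$. For $i\leq\ell$ we
have $\beta_{n+1-i}(a)\leq\beta\leq\beta_i(a)$. So the span of $e_i$ and $e_{n+1-i}$
contains a unit vector $v_i$ with $\ip{B_av_i}{v_i}=\beta$. The vectors
\[
v_1,\dots,v_\ell,\ e_{\ell+1},\dots,e_{n-\ell}
\]
are orthonormal, and the compression of $B_a$ to their span is diagonal in this
basis. It has norm $\beta$ and trace at least $\ell\beta$. Let $E$ be the intersection
of this span with $a^\perp$, and let $m=\dim E$, so that
$n-\ell-1\leq m\leq n-\ell$. The compression of $B_a$ to $E$ has norm at most $\beta$
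and trace at least $(\ell-1)\beta\geq m\beta/5$.

If $C_1$ is large enough, the restriction $G$ of $F^a$ to $E\cap\B^n$ therefore
satisfies the hypotheses of Proposition~\ref{P:step} with $\epsilon=\alpha/20$. Let
$b\in E$ and $Q$ be as in that proposition, and put $a'=\varphi_a(b)$. The defect of
$G$ is the restriction of the defect of $F^a$, and $m/2-2\geq\ell$. By
Lemma~\ref{L:inv} and the min--max principle,
\begin{equation}\label{E:grow1}
\beta_\ell(a')\geq\frac{Q-1}{2Q}\geq\min\{1/4,\,8\beta\}.
\end{equation}
We have $F(a')=\varphi_{F(a)}(G(b))$ and $\ip ba=0$. Thus \eqref{E:phi} gives
\[
1-|a'|^2=(1-|a|^2)(1-|b|^2),\qquad
1-|F(a')|^2\geq\tfrac14(1-|F(a)|^2)(1-|G(b)|^2),
\]
and consequently
\begin{equation}\label{E:grow2}
\Psi(a')\geq\tfrac14\,Q\,(1-|b|^2)^{1-\alpha}\,\Psi(a)\geq8\beta\,\Psi(a).
\end{equation}

We now repeat the passage from $a$ to $a'$. By \eqref{E:grow1}, after finitely many
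steps we have $\beta_\ell\geq1/4$, and this inequality persists. From then on,
$\Psi$ at least doubles at each step, by \eqref{E:grow2}. This contradicts
\eqref{E:growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Adding zero components if necessary, we may assume that $N>n$. We may also assume
that $(0,\dots,0,1)\in M$. By Lewy's extension theorem (see \cite[Chapter VIII]{BER}),
for small $\delta>0$ the map $H$ extends to a holomorphic map $F$ on
\[
\Omega=\{z\in\B^n\colon|1-z_n|<\delta\},
\]
continuous up to $M$. The domain $\Omega$ is a union of $(n-1)$--dimensional balls
$\Omega\cap\{z_n=\mathrm{const}\}$ whose boundaries lie in $M$. By the maximum
principle, either $F$ is constant or $F(\Omega)\subset\B^N$. In the second case,
rescale one of these balls to $\B^{n-1}$. The Poisson formula on the discs through
its centre gives $|F(r\zeta)-F(\zeta)|=O((1-r)^\alpha)$, uniformly in $\zeta$. Hence
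the restriction of $F$ satisfies \eqref{E:growth}, and Theorem~\ref{T:rank} applies to
it if $C_0$ is large enough. By Lemma~\ref{L:inv}, for every $a\in\Omega$ there are
$v\in\C^{n-1}\times\{0\}$, $v\neq0$, and $\lambda\in\C$ for which \eqref{E:line}
holds. This is trivially true in the first case as well.

Comparing Taylor coefficients in $w$ shows that the triples $(a,v,\lambda)$ with this
property form a complex--analytic subset of
$\Omega\times(\C^{n-1}\setminus\{0\})\times\C$. This set is a countable union of
complex manifolds, and it projects onto $\Omega$. By Sard's theorem, the projection
of one of these manifolds is a submersion at some point. Thus $v=v(a)$ and
$\lambda=\lambda(a)$ can be chosen holomorphically near some $a_0\in\Omega$.

Let $\Sigma$ be a small piece of a complex hyperplane through $a_0$ transverse to
$v(a_0)$. Define $\Phi\colon\Sigma\times\C\to\C^n$ by $\Phi(a,w)=a+wv(a)$. For each
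$a$, the set $\Delta_a=\{w\colon\Phi(a,w)\in\B^n\}$ is a disc. Its image lies in
$\Omega$, because the last component of $v(a)$ vanishes. So \eqref{E:line} holds on
$\Delta_a$. The Jacobian of $\Phi$ at $(a_0,w)$ is a polynomial in $w$ which does not
vanish at $0$. Choose $w_0\in\partial\Delta_{a_0}$ at which this polynomial is nonzero
and $\lambda(a_0)w_0\neq1$. Then $\Phi$ is biholomorphic near $(a_0,w_0)$, and the
right hand side of \eqref{E:line} extends $F$ holomorphically to a full neighbourhood
of $\Phi(a_0,w_0)\in M$.

A nonconstant holomorphic germ which sends a piece of $\partial\B^n$, $n\geq2$, into
$\partial\B^N$ is the germ of a rational proper map $\B^n\to\B^N$
\cite[Theorem 1.4]{Fo2}. Such a map is holomorphic near $\overline{\B^n}$ \cite{CS}.
So $H$ agrees on an open subset of $M$ with a rational map which is holomorphic near
$\overline{\B^n}$. Since $M$ is connected, Lewy's theorem and boundary uniqueness for
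holomorphic functions show that the two maps agree on all of $M$.
\end{proof}

\section{Construction of nonrational maps}

We now prove Theorem~\ref{T:sharp}. As in \cite{Lo}, \cite{Fo1} and \cite{St}, we
repeatedly add sums of peak functions whose coefficients are orthogonal to the
current map. To keep $N$ close to $n$, we choose the coefficients at random.

In this section $\Sp=\partial\B^n$, the dimension $n$ is large, and the constants
implied by $O(\cdot)$ are absolute. For an integer $\lambda\geq1$, the function
\[
d(z,w)=(\lambda|1-\ip zw|)^{1/2}
\]
is a metric on $\Sp$. We write $\Lip_\lambda$ for the corresponding Lipschitz
constant. With respect to $\nu=\lambda^n\sigma$, a ball of radius $r$ has measure at
most $2^nr^{2n}$, and at least $2^{-n}r^{2n}$ if $r\leq1$ \cite[\S5.1]{Ru}.

A holomorphic polynomial map $P$ of degree at most $k\lambda$ satisfies
\begin{equation}\label{E:bern}
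\Lip_\lambda P\leq8\sqrt k\,\max_\Sp|P| .
\end{equation}
Indeed, put $j=k\lambda$ and $r=j/(j+1)$. Then $|P|\leq e\max_\Sp|P|$ on the ball of
radius $1/r$. The Schwarz lemma gives
$|P(z)-P(w)|\leq2e|\varphi_{rz}(rw)|\max_\Sp|P|$, and
$|\varphi_{rz}(rw)|^2\leq2j|1-\ip zw|$ by \eqref{E:phi}.

Call a polynomial map $F\colon\C^n\to\C^N$ \emph{$(\delta,\lambda)$--admissible} if
$F$ and $\rho=1-|F|^2$ satisfy, on $\Sp$,
\[
\delta\leq\rho\leq3\delta,\qquad\Lip_\lambda F\leq\sqrt\delta/n^2,\qquad
\Lip_\lambda\rho\leq\delta/n^2 .
\]

\begin{lem}\label{L:add}
Let $n\geq C$, $n^{-1/2}\leq\theta\leq1/8$ and $N\geq C\theta^{-2}n\log n$. Suppose
that $F$ is $(\delta,\lambda)$--admissible. Then there is a polynomial map $g$, whose
monomials have degrees in $[10n\lambda,20n\lambda]$, such that
$\delta/4\leq|g|^2\leq C\delta$ on $\Sp$ and $F+g$ is
$(\theta\delta,n^7\lambda)$--admissible.
\end{lem}

\begin{proof}
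For $p\in\Sp$, put
\[
\phi_p(z)=\frac1\lambda\sum_{j=\lambda}^{2\lambda-1}\ip zp^j,\qquad
\psi_p=\phi_p^{10n}.
\]
For $z\in\Sp$ and $d=d(z,p)$, we have $|\phi_p(z)|\leq\min(1,2d^{-2})$ and
$|1-\phi_p(z)|\leq2d^2$. The integral $Z=\int|\psi_p(z)|^2d\nu(p)$ does not depend on
$z\in\Sp$. Its integrand is at least $1/4$ where $d^2\leq1/(40n)$, so
$Z\geq n^{-2n}$.

Let $X\subset\Sp$ be a maximal $n^{-3}$--separated set. Partition $\Sp$ into Borel
sets $S_p$, $p\in X$, each contained in the closed ball of radius $n^{-3}$ about $p$.
A ball of radius $r\geq1$ contains at most $(8n^3r)^{2n}$ points of $X$. For
$x\in X$, let $X_x=\{p\in X\colon d(x,p)\leq n\}$. Summing over dyadic shells, we get
\begin{equation}\label{E:far}
\sum_{p\in X\setminus X_x}d(x,p)|\psi_p(x)|\leq n^{-10n},\qquad
\int_{d(x,p)>n/2}|\psi_p(x)|^2d\nu(p)\leq n^{-10n}.
\end{equation}
If $q\in S_p$, then $|\phi_p(x)-\phi_q(x)|\leq12n^{-3}$, by \eqref{E:bern} applied to
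$\phi_x$. Treating the cases $|\phi_q(x)|\geq1/n$ and $|\phi_q(x)|<1/n$ separately,
we find
\[
\bigl||\psi_p(x)|^2-|\psi_q(x)|^2\bigr|\leq\frac Cn|\psi_q(x)|^2+(2/n)^{20n}.
\]
We integrate this over the sets $S_p$ with $p\in X_x$ and use \eqref{E:far}. The
result is
\[
\sum_{p\in X_x}\nu(S_p)|\psi_p(x)|^2=(1+O(1/n))Z .
\]
Define $a_p\geq0$ by $a_p^2=\nu(S_p)(\rho(p)-2\theta\delta)/Z$. Then
$a_p\leq\sqrt{3\delta}\,n^n$. Since $F$ is admissible,
\begin{equation}\label{E:variance}
v_x:=\sum_{p\in X_x}a_p^2|\psi_p(x)|^2=\rho(x)-2\theta\delta+O(\delta/n)\leq4\delta .
\end{equation}

Let $\xi_p$, $p\in X$, be independent centred circular complex Gaussian vectors in
$\C^N$ with covariance $\Pi_p/N$, where $\Pi_p$ is the orthogonal projection onto
$F(p)^\perp$. Put
\[
g=\sum_{p\in X}a_p\psi_p\,\xi_p,\qquad g_x=\sum_{p\in X_x}a_p\psi_p(x)\,\xi_p .
\]
The covariance of $g_x$ is at most $(v_x/N)I$, and $\E|g_x|^2=v_x+O(\delta/N)$. For
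$p\in X_x$ we have $|\Pi_pF(x)|\leq|F(x)-F(p)|\leq\sqrt\delta/n$. Hence
$\ip{g_x}{F(x)}$ is a complex Gaussian variable of variance at most
$4\delta^2/(Nn^2)$. Let $A_x$ be the event that at least one of the inequalities
\[
|\xi_x|\leq2,\qquad\bigl||g_x|^2-\E|g_x|^2\bigr|\leq\theta\delta/2,\qquad
|\ip{g_x}{F(x)}|\leq2\delta/n
\]
fails. By Bernstein's inequality for sums of independent exponential variables, $A_x$
has probability at most $C\exp(-c\theta^2N)$. It depends only on the $\xi_p$ with
$p\in X_x$. So it is independent of the family of all other such events, apart from
at most $(16n^4)^{2n}\leq n^{9n}$ of them.

The Lov\'asz local lemma \cite[Chapter 5]{AS} states that finitely many events, each
of probability at most $p_0$ and each independent of all but $d_0$ of the others, can
be avoided simultaneously if $ep_0(d_0+1)\leq1$. Our assumption on $N$ therefore
allows us to fix the $\xi_p$ so that no $A_x$ occurs.

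Let $u=\ip gF$. The terms of $g(x)$ with $p\notin X_x$ are controlled by
\eqref{E:far}. For their contribution to $u(x)$ we use
$|\ip{\xi_p}{F(x)}|=|\ip{\xi_p}{F(x)-F(p)}|\leq2\sqrt\delta\,d(x,p)$. Together with
\eqref{E:variance}, this gives, for all $x\in X$,
\begin{equation}\label{E:net}
\bigl||g(x)|^2-\rho(x)+2\theta\delta\bigr|\leq\theta\delta/2+C\delta/n,\qquad
|u(x)|\leq C\delta/n .
\end{equation}

It remains to pass from $X$ to $\Sp$. By \eqref{E:bern},
$\max_\Sp|g|\leq\max_X|g|+Cn^{-5/2}\max_\Sp|g|$. Hence $|g|\leq C\sqrt\delta$ on $\Sp$
and $\Lip_\lambda g\leq C\sqrt{n\delta}$. Put $K=\max_\Sp|u|+\delta/n$. For
$x,z\in\Sp$ and $d=d(x,z)$ we have
\[
|\ip{g(z)}{F(x)}-u(z)|\leq C\delta n^{-2}d\leq CKd .
\]
So the holomorphic polynomial $P_x(z)=\ip{g(z)}{F(x)}\,\phi_x(z)$ is bounded by $CK$
on $\Sp$, and $\Lip_\lambda P_x\leq C\sqrt n\,K$ by \eqref{E:bern}. Moreover,
$P_x(x)=u(x)$, and $|P_x(z)-u(z)|\leq CKd$ if $d\leq1$. It follows that
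$|u(z)-u(x)|\leq C\sqrt n\,Kd$ for $d\leq1$, and this is trivial for $d>1$. Now
\eqref{E:net} gives $K\leq C\delta/n+Cn^{-5/2}K$. Thus $|u|\leq C\delta/n$ and
$\Lip_\lambda u\leq C\delta$.

The function $\tilde\rho=1-|F+g|^2=\rho-|g|^2-2\real u$ therefore satisfies
$\Lip_\lambda\tilde\rho\leq C\sqrt n\,\delta$. By \eqref{E:net},
\[
|\tilde\rho-2\theta\delta|\leq\theta\delta/2+C\delta/n\leq\theta\delta
\qquad\text{on }\Sp .
\]
This also shows that $|g|^2\geq\delta/4$. Finally, replacing $\lambda$ by
$n^7\lambda$ divides Lipschitz constants by $n^{7/2}$. Those of $F+g$ and
$\tilde\rho$ become at most $C\sqrt\delta/n^3$ and $C\delta/n^3$. Since
$\theta\geq n^{-1/2}$, the map $F+g$ is $(\theta\delta,n^7\lambda)$--admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
Put $\theta=n^{-14\alpha}$ and $\lambda_j=n^{7j}$. If $C_0$ is large enough, then
$n^{-1/2}\leq\theta\leq1/8$ and $\theta^2N\geq n^{1+2\alpha}\geq Cn\log n$. The zero
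map is $(1,1)$--admissible. Repeated use of Lemma~\ref{L:add} produces polynomial
maps $g_0,g_1,\dots$ such that $g_0+\dots+g_{j-1}$ is
$(\theta^j,\lambda_j)$--admissible and
\[
\tfrac12\lambda_j^{-\alpha}\leq|g_j|\leq C\lambda_j^{-\alpha}\qquad\text{on }\Sp .
\]
The sum $F=\sum g_j$ is holomorphic in $\B^n$ and continuous on $\overline{\B^n}$. It
satisfies $F(0)=0$ and $|F|=1$ on $\Sp$, so it is a proper map into $\B^N$. As $g_j$
has degree at most $20n\lambda_j$, we have $\|g_j'\|\leq Cn\lambda_j^{1-\alpha}$ on
$\overline{\B^n}$. Hence
\[
|F(z)-F(w)|\leq Cn\sum_j\lambda_j^{-\alpha}\min\{1,\lambda_j|z-w|\}
\leq C_{n,\alpha}|z-w|^\alpha .
\]
The maps $g_j$ are disjoint blocks of the Taylor series of $F$, and they decay only
like a power of their degrees. So $F$ is not holomorphic in any neighbourhood of
$\overline{\B^n}$. By \cite{CS}, it is not rational.
\end{proof}

\end{document}
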